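\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\pp}{{\mathfrak p}}
\newcommand{\qq}{{\mathfrak q}}
\DeclareMathOperator{\ord}{ord}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{notationassumption}[theorem]{Notation and Assumptions}
\numberwithin{equation}{section}

\begin{document}

\title[Hilbert's Tenth Problem in positive characteristic]{A Short Proof
that Hilbert's Tenth Problem is Undecidable over Every Function Field of
Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Eisentr\"ager and Shlapentokh proved that Hilbert's Tenth Problem is
undecidable over every function field of characteristic $p>0$ that does
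not contain $\overline{\F}_p$. We give a short elementary proof, which
treats all $p$ alike and needs no hypothesis on the constant field. Norm
equations and class field theory are replaced by one additive equation,
which is solved by rotating the digits of an exponent. The undecidability
of the first-order theory without parameters follows at once.
\end{abstract}

\keywords{Undecidability, Hilbert's Tenth Problem, function fields}
\maketitle

\section{Introduction}\label{intro}

The tenth of Hilbert's problems asks for a procedure that recognizes which
polynomial equations over $\Z$ have integer solutions. By the work of
Davis, Putnam and Robinson \cite{DPR61} and of Matiyasevich \cite{Mat70}
there is none, and the same is true for solutions in positive integers.

For function fields of characteristic $p>0$, the analogous result was
obtained for rational function fields over finite fields by Pheidas
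\cite{Phe91} ($p$ odd) and Videla \cite{Vid94} ($p=2$). It was extended by
Kim and Roush \cite{KR92}, Shlapentokh \cite{Shl96,Shl00} and
Eisentr\"ager \cite{Eis03}. Eisentr\"ager and Shlapentokh \cite{ES17} then
proved it for every function field not containing $\overline{\F}_p$. The
purpose of this paper is to give a simple proof of their theorem. The
proof makes no use of the restriction on the constants, so we omit that
restriction from the statement.

Here a \emph{function field} is a finite extension $K$ of $k(T)$, where
$k$ is an arbitrary field and $T$ is transcendental over $k$. Since $k$ is
arbitrary, function fields in several variables are included. A
\emph{prime} $\pp$ of $K$ is a discrete valuation $\ord_\pp$ of $K$ with
value group $\Z$ that is trivial on $k$. An element of $K$ is
\emph{constant} if it is algebraic over $k$.

\begin{theorem}\label{main}
Let $K$ be any function field of characteristic $p>0$, and let $t\in K$
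have order $1$ at some prime of $K$. Then no algorithm decides whether a
polynomial equation with coefficients in $\F_p[t]$ has a solution in $K$.
\end{theorem}

Such a $t$ always exists. So Theorem~\ref{main} contains
\cite[Theorem 1.2]{ES17}, with $\F_p(t)$ as the finitely generated field
of coefficients. It also contains the countable case
\cite[Theorem 1.1]{ES17}, because an algorithm for all equations over a
recursively presented $K$ would apply to those over $\F_p[t]$. The
first-order result \cite[Theorem 1.3]{ES17} comes out of the same
argument.

\begin{theorem}\label{first-order}
Every function field of positive characteristic has an undecidable
first-order theory in the language of rings without parameters.
\end{theorem}

Following Pheidas, the proofs cited above have two parts: an existential
definition of the relation $y=x^{p^s}$, and an existential condition that
forces integrality at a prime. In \cite{ES17} the first part is built in
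three stages from height bounds and a descent. The second uses a tower of
cyclic extensions and the Hasse norm theorem. It needs a suitable
extension of the constant field, which is the reason for the hypothesis on
$\overline{\F}_p$. Pasten \cite{Pas17} found a much shorter treatment of
the first part for odd $p$. The simplest complete proof known to us is
that of Daans \cite{Daa25}, who adds to Pasten's theorem a separate
argument for $p=2$, and who obtains integrality by adapting Dittmann's
method \cite{Dit18}, which is based on central simple algebras over global
fields. Daans keeps the hypothesis on $\overline{\F}_p$, but allows any
non-constant $t$.

Some function fields containing $\overline{\F}_p$ are treated in
\cite{Eis12} and \cite{BDD23}. Very recently Fehm \cite{Feh26} obtained
Theorem~\ref{main} for all rational function fields $k(t)$. He deduces it
from a much stronger definability theorem, which rests on a companion
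paper using the finiteness of certain Tate--Shafarevich groups. We know of
no earlier proof for function fields of arbitrary curves over
algebraically closed fields of characteristic $p$.

Our main simplification concerns integrality. The reduction needs only a
set of integral elements that contains the powers of $t$, and for these
elements one can write down the witnesses by hand. For a fixed power $q$
of $p$ we use the equation
\[
x_0^q+t\,x_1^q+t^2x_2^q=x_0+u\,x_1+u^2x_2,\qquad u=t^{q^s}.
\]
A comparison of orders shows that its solutions are integral. When the
$x_j$ are sums of powers of $t$, the left side attaches a base $q$ digit
at one end of each exponent, and the right side attaches it at the other
end. So every cyclic word gives a solution, and if the digit $2$ occurs
only once in the word, then $x_2$ is a single power of $t$. This equation
was suggested by the curves $x-a(t)x^p=y^p$ of Abramovich and Voloch
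\cite{AV96}, who used orbits of exponents in a similar way to produce many
rational points. What we add is the marking digit, which isolates a
monomial, and the application to integrality.

The other two ingredients are adapted from earlier work. The reduction in
Section~\ref{sec:reduction} is that of Pheidas \cite{Phe87,Phe91}.
Sections~\ref{sec:prelim} and~\ref{sec:powers} are a variant of Pasten's
argument \cite[Theorem 1.6]{Pas17}. We use $(q-1)$-th powers where he uses
squares, so that $p=2$ is no longer special. We prove all of this in full.
The only outside inputs are the undecidability of Hilbert's Tenth Problem
over the positive integers and the textbook facts listed in
Section~\ref{sec:prelim}. We neither use nor reprove the finer
definability statements of \cite{ES17}.

The paper is arranged as follows. Section~\ref{sec:reduction} reduces
Theorem~\ref{main} to the construction of two sets $R$ and $S$. After a
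count of zeros in Section~\ref{sec:prelim}, we construct $R$ in
Section~\ref{sec:powers} and $S$ in Section~\ref{sec:integral}.
Theorem~\ref{first-order} is proved in Section~\ref{sec:firstorder}.

\section{From two Diophantine sets to undecidability}\label{sec:reduction}

Fix $K$, a prime $\pp$ of $K$, and $t\in K$ with $\ord_\pp t=1$. We call a
subset of $K^n$ \emph{Diophantine} if it is defined from polynomial
equations over $\F_p[t]$ by means of ``and'', ``or'' and existential
quantifiers. Such a definition can be effectively rewritten with a single
equation. Indeed, $f_1f_2=0$ says that $f_1=0$ or $f_2=0$, and
$f_1^2-tf_2^2=0$ says that $f_1=f_2=0$, because $t$ is not a square in
$K$. The condition $x\ne0$ is expressed by $\exists y\,(xy=1)$.

Let $q>2$ be a power of $p$. For positive integers $m,n$ write
$m\approx n$ if $n=q^sm$ for some $s\in\Z$. By a \emph{system} we mean a
finite set of conditions of the forms
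\begin{equation}\label{eq:system}
n_i=1,\qquad n_i+n_j=n_l,\qquad n_i\approx n_j
\end{equation}
on unknown positive integers. A relation on $\Z_{>0}$ is
\emph{expressible} if it is a projection of the solution set of a system.
The next lemma is essentially due to Pheidas \cite{Phe87}. Relations like
$\approx$ go back to Denef \cite{Den79}.

\begin{lemma}\label{mult}
The relation $r=mn$ is expressible.
\end{lemma}

\begin{proof}
The order relation is expressible by addition, and $Q\approx1$ says that
$Q\in\{1,q,q^2,\dots\}$. For such $Q$ we claim that
\[
z=Qn\iff qz+Q\approx qn+1\ \text{ and }\ qz+2Q\approx qn+2 .
\]
The forward implication is clear. Conversely, since $q\nmid qn+1$, the
first condition gives $qz+Q=Q'(qn+1)$ with $Q'\in\{1,q,q^2,\dots\}$. If
$Q'\neq Q$, then the lowest nonzero base $q$ digit of
$qz+2Q=Q'(qn+1)+Q$ is $1$, whereas by the second condition it is $2$. So
$Q'=Q$ and $z=Qn$. Thus multiplication by a variable power of $q$ is
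expressible.

Next, $r=mn$ if and only if there are powers $Q,U$ of $q$ such that
$m,n,r<Q$ and, with $B=Q^2-1$,
\[
U\equiv 1+nB,\qquad mU\equiv m+rB \pmod{B^2}.
\]
Indeed, if $r=mn$, take $Q$ large and $U=(1+B)^n$. Conversely, the
congruences give $mn\equiv r\pmod B$, and both numbers lie between $1$ and
$B$.

Finally, write each congruence $X\equiv Y$ as $X+hB^2=Y+h'B^2$ with new
unknowns $h,h'$. Substitute $B=Q^2-1$, expand, and move the negative terms
to the other side. The resulting equations involve only addition and
multiplication by $Q$ and by $U$.
\end{proof}

For $s<0$, the equation $y=x^{q^s}$ will mean $x=y^{q^{-s}}$.

\begin{proposition}\label{reduction}
Suppose that $R\subseteq K^2$ and $S\subseteq K$ are Diophantine sets with
the following properties.
\begin{enumerate}
\item[(R1)] If $(x,y)\in R$ and $x,y$ are both non-constant, then
  $y=x^{q^s}$ for some $s\in\Z$.
\item[(R2)] $(x,x^{q^s})\in R$ for all $x\in K$ and $s\ge0$.
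\item[(S1)] Every $x\in S$ is nonzero and has $\ord_\pp x>0$.
\item[(S2)] $t^n\in S$ for all $n>0$.
\end{enumerate}
Then the conclusion of Theorem~\ref{main} holds for $K$ and $t$.
\end{proposition}

\begin{proof}
By Lemma~\ref{mult}, a polynomial equation over $\Z$ in positive integer
unknowns can be effectively converted into a system. So the solvability of
systems is undecidable.

Given a system, take an unknown $x_i\in S$ for each $n_i$, and replace the
conditions \eqref{eq:system} by
\begin{equation}\label{eq:translation}
x_i=t,\qquad x_ix_j=x_l,\qquad
\bigl((x_i,x_j)\in R\ \text{ or }\ (x_j,x_i)\in R\bigr),
\end{equation}
respectively. If $(n_i)$ solves the system, then $x_i=t^{n_i}$ satisfies
the new conditions, by (R2) and (S2). Conversely, let $(x_i)$ satisfy the
new conditions. By (S1) the numbers $n_i=\ord_\pp x_i$ are positive
integers, and in particular the $x_i$ are non-constant. By (R1), $(n_i)$
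solves the system. Since the new conditions can be effectively rewritten
as one equation over $\F_p[t]$, the proposition follows.
\end{proof}

\section{Preliminaries on zeros of functions}\label{sec:prelim}

\begin{notationassumption}\label{notation}
The following will be in force for the rest of the paper.
\begin{itemize}
\item $F$ is the algebraic closure of $k$ in an algebraic closure of $K$.
\item $M=KF$. This is a function field in one variable over $F$, and $g$
  is its genus.
\item $q=p^a$ is a fixed power of $p$ with $q\ge 8g+12$.
\item For $f\in M^\times$, the \emph{height} $H(f)$ is the number of poles
  of $f$, counted with multiplicity.
\end{itemize}
\end{notationassumption}

We use the following standard facts \cite[Chapters 1, 3 and 4]{Sti09}. A
nonzero $f\in M$ has $H(f)$ zeros, counted with multiplicity, and $H(f)>0$
unless $f\in F$. If $f$ is not a $p$-th power in $M$, then the
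differential $df$ is nonzero and its divisor has degree $2g-2$. At every
prime $\qq$ of $M$ we have $\ord_\qq df\ge\ord_\qq f-1$, and $df$ is
regular wherever $f$ is.

\begin{lemma}\label{simplezeros}
Let $X\in M$ have height $h$, and assume that $X$ is not a $p$-th power.
Then $X^q-X$ has at least $(q-4)h-4g+4$ simple zeros.
\end{lemma}

\begin{proof}
Count with multiplicity. The differential $d(X^q-X)=-dX$ has at most $2h$
poles, and hence at most $2h+2g-2$ zeros. A zero of $X^q-X$ of order
$e\ge2$ is a zero of this differential of order at least $e-1\ge e/2$. So
the multiple zeros account for at most $4h+4g-4$ of the $qh$ zeros of
$X^q-X$.
\end{proof}

\section{Defining $q^s$-th powers}\label{sec:powers}

\begin{definition}
Let $R$ be the set of $(x,y)\in K^2$ such that for every $c\in\F_q$ there
is an element $z_c$ of the ring $K\otimes_{\F_p}\F_q$ with
\begin{equation}\label{eq:R}
y-c=(x-c)\,z_c^{\,q-1}.
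\end{equation}
\end{definition}

A basis of $\F_q$ over $\F_p$ is a basis of $K\otimes_{\F_p}\F_q$ over
$K$. In these coordinates \eqref{eq:R} becomes a set of $a$ polynomial
equations over $\F_p$ with unknowns in $K$. Hence $R$ is Diophantine.

\begin{proposition}\label{frobenius}
The set $R$ satisfies \textup{(R1)} and \textup{(R2)}.
\end{proposition}

\begin{proof}
Let $(x,y)\in R$ with $x,y$ non-constant. Applying the multiplication map
$K\otimes_{\F_p}\F_q\to M$, we obtain \eqref{eq:R} with $z_c\in M$, and
$z_c\ne0$ because $y\ne c$. Taking a $p$-th root divides the height by
$p$, so we can write $x=X^{p^i}$ and $y=Y^{p^j}$, where $X,Y\in M$ are not
$p$-th powers. We may interchange $x$ and $y$ by inverting the $z_c$, so
assume that $h=H(X)\ge H(Y)$. Choose $r$ with $0\le r<a$ and
$r+j\equiv i\pmod a$. It suffices to show that $Y=X^{p^r}$, for then
$y=x^{q^s}$ with $s=(r+j-i)/a$.

Let $\qq$ be a simple zero of $X^q-X$ that is not a pole of $Y$. Then
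$\ord_\qq(X-b)=1$ for some $b\in\F_q$. Put $c=b^{p^i}$, so that
$\ord_\qq(x-c)=p^i$. By \eqref{eq:R},
\[
\ord_\qq(y-c)\equiv p^i\not\equiv0\pmod{q-1}.
\]
As $\qq$ is not a pole of $y$, it must be a zero of $y-c$. Therefore
$Y(\qq)^{p^j}=b^{p^i}=(b^{p^r})^{p^j}$, and so $Y-X^{p^r}$ vanishes at
$\qq$.

By Lemma~\ref{simplezeros} there are at least $(q-5)h-4g+4$ such primes
$\qq$. On the other hand, $Y-X^{p^r}$ has at most $h+p^rh\le(q/2+1)h$
poles, counted with multiplicity. The first bound exceeds the second,
since
\[
(q/2-6)h-4g+4\ \ge\ 4gh-4g+4\ >\ 0 .
\]
Hence $Y-X^{p^r}=0$, which proves (R1).

For (R2), note that $x^{q^s}-c=(x-c)^{q^s}$, and take
$z_c=(x-c)^{(q^s-1)/(q-1)}$.
\end{proof}

\section{A set of integral elements containing the powers of $t$}
\label{sec:integral}

\begin{definition}
Let $E$ be the Diophantine set of all $x_2\in K$ for which there are
$u,x_0,x_1\in K$ with $(t,u)\in R$ and
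\begin{equation}\label{eq:E}
x_0^q+t\,x_1^q+t^2x_2^q=x_0+u\,x_1+u^2x_2 .
\end{equation}
\end{definition}

We show first that the solutions are integral, and then that there are
enough of them.

\begin{lemma}\label{integral}
No element of $E$ has a pole at $\pp$.
\end{lemma}

\begin{proof}
By (R1), either $u$ is constant or $u=t^{q^s}$ for some $s\in\Z$. In both
cases $\ord_\pp u\ge0$. Suppose that $\mu=\min_j\ord_\pp x_j$ is negative.
The right side of \eqref{eq:E} has order at least $\mu$. The nonzero terms
on the left have orders that are distinct modulo $q$, so the order of the
left side is the least of them. This is at most $q\mu+2$, which is less
than $\mu$ because $q>3$. We have a contradiction.
\end{proof}

\begin{lemma}\label{rotation}
If all base $q$ digits of the integer $m\ge0$ are $0$ or $1$, then
$t^m\in E$.
\end{lemma}

\begin{proof}
Choose $s\ge1$ with $m<q^s$ and put $u=t^{q^s}$. Then $(t,u)\in R$ by
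(R2). For a word $w=d_0d_1\dots d_l$ in the digits $0,1,2$, put
\[
[w]=t^{d_0+d_1q+\dots+d_lq^l}.
\]
If $w$ has length $s$ and $j$ is a digit, then the concatenations $jw$ and
$wj$ satisfy
\[
[jw]=t^j[w]^q,\qquad [wj]=u^j[w].
\]
Let $w_0$ be the word of length $s$ formed by the digits of $m$, lowest
first. Let $W$ be the set of cyclic rotations of the word $2w_0$, and put
\[
x_j=\sum_{w\,:\,jw\in W}[w]\qquad(j=0,1,2).
\]
Since $jw\in W$ if and only if $wj\in W$, sorting the words of $W$ by
their first digit and by their last digit gives
\[
\sum_{j=0}^2t^jx_j^q=\sum_{v\in W}[v]=\sum_{j=0}^2u^jx_j .
\]
This is \eqref{eq:E}. The only word in $W$ that begins with $2$ is $2w_0$,
so $x_2=[w_0]=t^m$.
\end{proof}

For example, $m=1$ and $s=2$ give $W=\{210,102,021\}$ and
$(x_0,x_1,x_2)=(t^{2+q},t^{2q},t)$. Both sides of \eqref{eq:E} are then
equal to $t^{2+q}+t^{1+2q^2}+t^{2q+q^2}$.

\begin{proof}[Proof of Theorem~\ref{main}]
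Let $S$ be the set of nonzero products $t\,y_1\cdots y_{q-1}$ with all
$y_i\in E$. This set is Diophantine, and it satisfies (S1) by
Lemma~\ref{integral}. Given $n>0$, write $n-1=m_1+\dots+m_{q-1}$, where
$m_i$ has the base $q$ digit $1$ in the places where the digit of $n-1$ is
at least $i$, and the digit $0$ elsewhere. By Lemma~\ref{rotation},
$t^n=t\cdot t^{m_1}\cdots t^{m_{q-1}}$ lies in $S$, so (S2) holds. The
theorem now follows from Propositions~\ref{frobenius}
and~\ref{reduction}.
\end{proof}

\section{First-order undecidability without parameters}
\label{sec:firstorder}

\begin{proof}[Proof of Theorem~\ref{first-order}]
Given a system, write out the conditions $x_i\in S$ and
\eqref{eq:translation} using our definitions of $R$ and $S$, quantify all
unknowns existentially, and replace $t$ by a variable $\tau$. This gives
an existential formula $\varphi(\tau)$ in the language of rings without
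parameters.

If the system has no solution, then $\varphi(t)$ is false in $K$, by the
proof of Proposition~\ref{reduction}. If it has a solution, then
$\varphi(\tau)$ is true for every nonzero $\tau\in K$, because the
identities proving (R2) and (S2) remain valid with any such $\tau$ in
place of $t$. So the system is solvable if and only if $K$ satisfies the
sentence $\forall\tau\,(\tau=0\vee\varphi(\tau))$.
\end{proof}

\begin{thebibliography}{BDD23}

\bibitem[AV96]{AV96} D.~Abramovich and J.~F. Voloch, \emph{Lang's
conjectures, fibered powers, and uniformity}, New York J. Math. \textbf{2}
(1996), 20--34.

\bibitem[BDD23]{BDD23} K.~J. Becher, N.~Daans and P.~Dittmann,
\emph{Uniform existential definitions of valuations in function fields in
one variable}, arXiv:2311.06044.

\bibitem[Daa25]{Daa25} N.~Daans, \emph{Decidability of polynomial
equations over function fields in positive characteristic},
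arXiv:2509.02290.

\bibitem[DPR61]{DPR61} M.~Davis, H.~Putnam and J.~Robinson, \emph{The
decision problem for exponential diophantine equations}, Ann. of Math. (2)
\textbf{74} (1961), 425--436.

\bibitem[Den79]{Den79} J.~Denef, \emph{The Diophantine problem for
polynomial rings of positive characteristic}, Logic Colloquium '78,
North-Holland, 1979, 131--145.

\bibitem[Dit18]{Dit18} P.~Dittmann, \emph{Irreducibility of polynomials
over global fields is diophantine}, Compos. Math. \textbf{154} (2018),
761--772.

\bibitem[Eis03]{Eis03} K.~Eisentr\"ager, \emph{Hilbert's tenth problem for
algebraic function fields of characteristic 2}, Pacific J. Math.
\textbf{210} (2003), 261--281.

\bibitem[Eis12]{Eis12} K.~Eisentr\"ager, \emph{Hilbert's Tenth Problem for
function fields of varieties over algebraically closed fields of positive
characteristic}, Monatsh. Math. \textbf{168} (2012), 1--16.

\bibitem[ES17]{ES17} K.~Eisentr\"ager and A.~Shlapentokh, \emph{Hilbert's
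Tenth Problem over function fields of positive characteristic not
containing the algebraic closure of a finite field}, J. Eur. Math. Soc.
\textbf{19} (2017), 2103--2138. Theorem numbers refer to arXiv:1306.2669.

\bibitem[Feh26]{Feh26} A.~Fehm, \emph{Existential definability in
$\F_p(t)$}, arXiv:2612.11560.

\bibitem[KR92]{KR92} K.~H. Kim and F.~W. Roush, \emph{Diophantine
unsolvability for function fields over certain infinite fields of
characteristic $p$}, J. Algebra \textbf{152} (1992), 230--239.

\bibitem[Mat70]{Mat70} Yu.~V. Matiyasevich, \emph{The Diophantineness of
enumerable sets}, Dokl. Akad. Nauk SSSR \textbf{191} (1970), 279--282.

\bibitem[Pas17]{Pas17} H.~Pasten, \emph{Definability of Frobenius orbits
and a result on rational distance sets}, Monatsh. Math. \textbf{182}
(2017), 99--126.

\bibitem[Phe87]{Phe87} T.~Pheidas, \emph{An undecidability result for
power series rings of positive characteristic}, Proc. Amer. Math. Soc.
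\textbf{99} (1987), 364--366.

\bibitem[Phe91]{Phe91} T.~Pheidas, \emph{Hilbert's tenth problem for
fields of rational functions over finite fields}, Invent. Math.
\textbf{103} (1991), 1--8.

\bibitem[Shl96]{Shl96} A.~Shlapentokh, \emph{Diophantine undecidability
over algebraic function fields over finite fields of constants}, J. Number
Theory \textbf{58} (1996), 317--342.

\bibitem[Shl00]{Shl00} A.~Shlapentokh, \emph{Hilbert's tenth problem for
algebraic function fields over infinite fields of constants of positive
characteristic}, Pacific J. Math. \textbf{193} (2000), 463--500.

\bibitem[Sti09]{Sti09} H.~Stichtenoth, \emph{Algebraic Function Fields and
Codes}, 2nd ed., Graduate Texts in Mathematics 254, Springer, 2009.

\bibitem[Vid94]{Vid94} C.~R. Videla, \emph{Hilbert's tenth problem for
rational function fields in characteristic 2}, Proc. Amer. Math. Soc.
\textbf{120} (1994), 249--253.

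\end{thebibliography}

\end{document}
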